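# Boundedness of elliptic Calabi–Yau manifolds and of rationally connected manifolds with nef anticanonical class

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that projective elliptic Calabi–Yau manifolds of fixed dimension $d\ge 3$ form a bounded family. No section is assumed, and the conclusion holds up to isomorphism rather than up to flops. More generally, elliptic fibrations of K-trivial manifolds over rationally connected bases are bounded exactly when they have multisections of bounded degree, and this is automatic if $H^2(\mathcal O)=0$. The same method shows that rationally connected projective manifolds of fixed dimension with nef anticanonical class are bounded. The proofs use neither abundance nor termination of flips beyond [BCHM].

## 1. Introduction

All varieties are defined over $\mathbb C$.

Fano and K-trivial varieties are two of the building blocks of birational geometry. Fano manifolds of given dimension lie in finitely many families [KMM], as do $\epsilon$-lc Fano varieties [Bir21]. When $-K$ is only nef, the Minimal Model Program typically gives boundedness up to isomorphism in codimension one. This is much weaker, because one variety can have infinitely many small modifications. We close this gap for two classes of manifolds.

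### Boundedness for elliptic Calabi–Yau manifolds

A *Calabi–Yau manifold* is a simply connected projective manifold $Y$ with $K_Y\sim0$ and $H^i(Y,\mathcal O_Y)=0$ for $0<i<\dim Y$. An *elliptic fibration* is a contraction whose general fibre is a curve of genus one.

Gross [Gro] bounded elliptic Calabi–Yau threefolds birationally. In any dimension, Birkar, Di Cerbo and Svaldi [BDS, Theorem 1.2] proved boundedness up to flops when there is a rational section. Engel, Filipazzi, Greer, Mauri and Svaldi [EFGMS] obtained birational boundedness without a section. Actual boundedness was proved in dimension three in [FHS], and for fourfolds not crepant to a quotient of a product in [FX].

**Theorem 1.1.** *Fix $d\geq3$. The Calabi–Yau manifolds of dimension $d$ that admit an elliptic fibration form a bounded family.*

This is a special case of the next result, which also bounds the fibration.

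**Theorem 1.2.** *Fix positive integers $d,n$. There is a constant $C$ with the following property. Suppose that*

1. *$Y$ is a projective manifold of dimension $d$ with $K_Y\equiv0$,*
2. *$f\colon Y\to X$ is an elliptic fibration with general fibre $F$,*
3. *$X$ is rationally connected, and*
4. *either $H^2(Y,\mathcal O_Y)=0$, or $f$ has a rational multisection of degree at most $n$.*

*Then $Y$ has a very ample divisor $L$ with $L^d\le C$ and $L\cdot F\le C$.*

For manifolds, this removes the flops and the bound on the torsion index from [BDS, Theorem 1.4], and replaces the section by (4). Condition (4) is sharp: the conclusion produces a multisection of degree at most $C$, and elliptic K3 surfaces show that (4) cannot be omitted.

### Boundedness for rationally connected manifolds

A conjecture going back to McKernan and Prokhorov predicts that rationally connected $\epsilon$-lc varieties of fixed dimension with nef anticanonical class are bounded; see [BDS, Conjecture 1.6]. Alexeev [Ale] proved it for surfaces. Up to isomorphism in codimension one, it was proved for threefolds in [BDS, Theorem 1.7] and in general by Birkar [Bir23]. We prove it for manifolds, extending the theorem of Kollár, Miyaoka and Mori from ample to nef anticanonical classes.

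**Theorem 1.3.** *Fix a positive integer $d$. The rationally connected projective manifolds $Y$ of dimension $d$ with $-K_Y$ nef form a bounded family.*

**Corollary 1.4.** *The manifolds in each of Theorems 1.1–1.3 have finitely many deformation types, and hence finitely many diffeomorphism types.*

Xu [Xu] has recently proved that rationally connected klt Calabi–Yau pairs of fixed dimension and index are bounded, assuming the existence of good minimal models. That assumption is classical up to dimension three, and a proof in all dimensions has been announced in [OAI]. Granting it, Xu's theorem bounds the bases in Theorem 1.1, and the methods of [FHS] and [EFGMS, §7] then offer another route to that theorem. Our proof is independent of [OAI] and [Xu], and Theorem 1.2 also covers manifolds outside the Calabi–Yau setting of [FHS] and [EFGMS].

Theorem 1.3 is not contained in [Xu] even if abundance is granted, because $Y$ need not carry a klt Calabi–Yau boundary. The blow-up of $\mathbb P^2$ at nine very general points is an example. We do not prove the conjecture for singular varieties: smoothness is used in Lemmas 3.3 and 5.1.

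### Strategy of proof

The argument has three parts.

1. In §4 and §6 we show that some ample class on $Y$ is a non-negative combination of bounded nef or effective divisors on a bounded birational model. The coefficients are not controlled. As in [BDS] and [Xu], the induction passes through Fano type fibrations.
2. In §3 we show that a rational polytope of pseudo-effective adjoint divisors contains only finitely many chambers with a *smooth* model. Multiplier ideals take the place of the minimal models used in Shokurov's polytope method. Kim [Kim] used the same ideals to prove a case of termination under a bound on the Cartier index.
3. In §5 we show that no new walls appear on a dense set of special fibres of a family. This adapts Wiśniewski's hard Lefschetz argument for the invariance of nef values [Wis].

## 2. Preliminaries

We use freely the negativity lemma, the cone, rationality and base point free theorems, and the results of [BCHM].

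### 2.1. Divisors and birational contractions

Let $V$ be a projective manifold with a very ample divisor $A$, and put $\deg D=D\cdot A^{\dim V-1}$. For a prime divisor $E$ over $V$, let $a(E)$ be its log discrepancy for $(V,0)$. An effective $\mathbb R$-divisor $D$ satisfies $\operatorname{mult}_xD\le\deg D$ at every point, and hence $\operatorname{mult}_ED\le a(E)\deg D$.

For big $D$, let $\sigma_E(D)$ be the infimum of $\operatorname{mult}_EG$ over effective $G\equiv D$. For pseudo-effective $D$, put $\sigma_E(D)=\lim_{\lambda\downarrow0}\sigma_E(D+\lambda A)$. This function is convex and homogeneous, and $0\le\sigma_E(D)\le a(E)\deg D$.

A *birational contraction* is a birational map whose inverse contracts no divisor. Let $\phi\colon V\dashrightarrow Y$ be one, with $Y$ smooth and projective. Let $p,q$ be the maps from a common resolution to $V,Y$, and put
$$\theta_Y(D)=p^*D-q^*\phi_*D .$$
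This $q$-exceptional divisor depends linearly on the numerical class of $D$. By negativity:

- if $D$ is nef, then $\theta_Y(D)\le0$;
- if $\phi_*D$ is nef and $p_*\theta_Y(D)\ge0$, then $\theta_Y(D)\ge0$.

Pushing forward effective divisors shows that, for pseudo-effective $D$,
$$\sigma_E(D)\ge\operatorname{mult}_E\theta_Y(D),\tag{2.1}$$
with equality if $\phi_*D$ is nef and $\theta_Y(D)\ge0$.

### 2.2. Boundedness

Polarised varieties, divisors on them, and rational maps between them are *bounded* if their degrees are bounded. For a divisor we take the degrees of its positive and negative parts, and for a map the degree of its graph. A nef Cartier divisor $N$ with $\deg N$ bounded on a bounded manifold $V$ is bounded up to linear equivalence, since $K_V+(\dim V+2)A+N$ is very ample.

A set is bounded if every sequence in it has a bounded subsequence. After passing to a subsequence, a bounded sequence consists of the fibres of a family over points $s_i$ of a smooth irreducible variety $S$, where every non-empty open subset of $S$ contains almost all $s_i$. Any construction on the geometric generic fibre spreads out after an étale base change, so it can be carried out in a bounded way.

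This applies to log resolutions. It also shows that if $V$ is bounded and $H^2(V,\mathcal O_V)=0$, then $N^1(V)_{\mathbb R}$ is spanned by bounded divisors, because the Picard number equals $b_2$ on every fibre.

### 2.3. Generalised pairs

We follow [BZ]. For a generalised pair $(X,B+M)$, we write $K_{X'}+B'+M'$ for the crepant pullback to a high smooth model $X'$, so that $M'$ is nef. The traces on another model $V$ are $B_V,M_V$, and $a_X(E)$ denotes the generalised log discrepancy.

We call $(X,B+M)$ *Calabi–Yau of index $l$* if it is projective and generalised klt, $lM'$ is Cartier, and $l(K_{X'}+B'+M')\sim0$. Then every $a_X(E)$ is a positive multiple of $1/l$. A projective manifold $Y$ with $-K_Y$ nef is always regarded as Calabi–Yau of index $1$, with $B=0$ and $M=-K_Y$.

**Theorem 2.1** ([BirV, Theorem 1.2]). *Fix $d$, $v$ and a finite set $\Phi\subset\mathbb Q_{>0}$. Let $(X,B+M)$ be a projective generalised lc pair of dimension $d$, with $M'=\sum\mu_jM_j'$ and each $M_j'$ nef Cartier. Suppose that the $\mu_j$ and the coefficients of $B$ lie in $\Phi$, and that $0<\operatorname{vol}(K_X+B+M)<v$. Then there are a bounded log smooth couple $(V,\Sigma)$ and a birational map $V\dashrightarrow X$ such that $\Sigma$ contains the exceptional divisors and the strict transform of $B$, and each $M'_j$ descends to a divisor of bounded degree on $V$.*

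**Lemma 2.2.** *Fix $d,q$ and a DCC set $\Phi\subset\mathbb Q$. There is $l$ with the following property. Let $(X,B+M)$ be a projective, rationally connected, generalised klt pair of dimension $d$, with $K_X+B+M\sim_{\mathbb Q}0$, $qM'$ Cartier, and the coefficients of $B$ in $\Phi$. Then it is Calabi–Yau of index $l$.*

*Proof* (cf. [Bir23, Corollary 1.8]). By the global ACC [BZ, Theorem 1.6], the coefficients lie in a finite set. Applying the same theorem after extracting a divisor of small log discrepancy shows that the pairs are generalised $\epsilon$-lc for a fixed $\epsilon>0$. By [Bir23, Theorem 1.7], the varieties $X$ are therefore bounded in codimension one.

Hence $H_1(X_{\rm reg},\mathbb Z)$ takes finitely many values. It is finite, since $H^1(X_{\rm reg},\mathbb Q)=IH^1(X)$ embeds in $H^1$ of a resolution. Its order kills all torsion in the class group of $X$, which proves the lemma. ∎

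### 2.4. Canonical bundle formula

Let $g\colon X\to Z$ be a contraction of normal projective varieties. Let $(X,B+M)$ be a generalised sub-pair with rational data and $K_X+B+M\sim_{\mathbb Q}g^*D$. For a prime divisor $P$ on a smooth model of $Z$, put
$$a_Z(P)=\min_E\ a_X(E)/\operatorname{mult}_E(P),\tag{2.2}$$
where $E$ runs over the divisors over $X$ dominating $P$. The discriminant $B_Z$ has coefficients $1-a_Z(P)$, and the moduli part is $M_Z=D-K_Z-B_Z$.

**Theorem 2.3.**

1. ([Fil, Theorem 1.4]) *If over the generic point of $Z$ the sub-pair is crepant to a generalised klt pair, then the moduli part is $\mathbb Q$-Cartier and nef on a high model of $Z$, and descends to that model.*
2. ([FM, Theorem 1.5]) *If $(X,B+M)$ is Calabi–Yau of index $l$ and $X$ is of Fano type over $Z$, then the coefficients of $B_Z$ lie in a DCC set and $qM_Z'$ is Cartier, for a suitable choice of $D$. The set and $q$ depend only on $l$ and $\dim X$.*

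### 2.5. Invariance of plurigenera

**Lemma 2.4.** *Let $(\mathcal V,\Sigma)\to S$ be a projective log smooth family over a smooth variety. Let $L=K_{\mathcal V}+\Delta+P$, where $\Delta$ is a $\mathbb Q$-divisor supported on $\Sigma$ with coefficients in $[0,1)$, and $P$ is a $\mathbb Q$-divisor ample on $\mathcal V_s$. Then, over a neighbourhood of $s$, the number $h^0(\mathcal V_t,mL)$ is independent of $t$ for all sufficiently divisible $m$. If $L$ is big on $\mathcal V_s$, the ample models of $L$ on the fibres form a flat family there.*

*Proof.* Near $s$, replace $P$ by a general effective representative with small coefficient, and apply [HMX, Theorem 4.2]. A Veronese subring of the relative section ring is then locally free and commutes with base change. It is finitely generated by [BCHM]. ∎

## 3. Finiteness of smooth models

Fix a log smooth projective couple $(V,\Sigma)$ of dimension $d$, a very ample divisor $A$, and pseudo-effective $\mathbb Q$-divisors
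$$L_j=K_V+\Delta_j+M_j\qquad(1\le j\le n),$$
where $M_j$ is nef and $0\le\Delta_j\le(1-\epsilon)\Sigma$, with $0<\epsilon<1$. Choose a positive integer $c$ such that all $cL_j$ are integral.

Let $\Pi\subset\mathbb R^n$ be the standard simplex. Put $L(t)=\sum t_jL_j$, and define $\Delta(t)$ and $M(t)$ likewise. For a birational contraction $\phi\colon V\dashrightarrow Y$ to a projective manifold, define the convex set
$$\Pi_Y=\{t\in\Pi\mid \phi_*L(t)\text{ is nef and }\theta_Y(L(t))\ge0\}.$$

**Theorem 3.1.** *There is a finite set $\Lambda\subset\Pi\cap\mathbb Q^n$ such that every $\Pi_Y$ is the convex hull of a subset of $\Lambda$.*

Consider the following bounded functions on the set of prime divisors over $V$, with the supremum norm:
$$\sigma(t)\colon E\mapsto\frac{\sigma_E(L(t))}{a(E)},\qquad \theta(t)\colon E\mapsto\frac{\operatorname{mult}_E\theta_Y(L(t))}{a(E)},\qquad u(t)=\sigma(t)-\theta(t).$$
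The function $\sigma$ is convex in $t$, is independent of $Y$, and satisfies $0\le\sigma\le C$ for a constant $C$. The function $\theta$ is linear in $t$. By (2.1), $u\ge0$, and $u$ vanishes on $\Pi_Y$.

**Lemma 3.2.** *Let $D$ be a pseudo-effective $\mathbb R$-divisor on $V$ and let $\eta>0$.*

1. *Every pseudo-effective $D'$ numerically close enough to $D$ satisfies $\sigma_E(D')\ge\sigma_E(D)-\eta a(E)$ for all $E$.*
2. *Some effective $G\equiv D+\eta A$ satisfies $\operatorname{mult}_EG\le\sigma_E(D)+\eta a(E)$ for all $E$.*

*In particular, $\sigma$ is norm-continuous on $\Pi$.*

*Proof.* We use the diminished multiplier ideals of [Hac]. Choose Cartier divisors $P_m$ such that $P_m-mD-K_V-(d+1)A$ is nef and $P_m-mD$ stays in a bounded subset of $N^1(V)_{\mathbb R}$.

Fix $m$. Choose ample $\mathbb R$-divisors $A_k\to0$ with $A_k-A_{k+1}$ ample and $mD+A_k$ rational. The ideals $J_k=\mathcal J(\|mD+A_k\|)$ decrease. By Nadel vanishing and Castelnuovo–Mumford regularity, $J_k(P_m)$ is globally generated for large $k$. Since $H^0(V,P_m)$ is finite-dimensional, the $J_k$ stabilise to an ideal $J$.

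The definition of multiplier ideals and subadditivity [Laz, §§9.5, 11.1] give
$$\sigma_E(mD+A_k)-a(E)\le\operatorname{ord}_EJ_k\le\sigma_E(mD+A_k).$$
Hence, for one fixed large $k$ and all $E$,
$$m\sigma_E(D)-a(E)\le\operatorname{ord}_EJ\le\sigma_E(mD+A_k)\le m\sigma_E(D).$$

For $D'$ near $D$, the class $mD+A_k-mD'$ is ample, so $m\sigma_E(D')\ge\sigma_E(mD+A_k)$. Taking $m>1/\eta$ proves (1).

Let $G_m$ be the divisor of a general section of $J(P_m)$. Its moving part is smooth on a log resolution of $J$, so $\operatorname{mult}_EG_m\le\operatorname{ord}_EJ+a(E)$. For large $m$, the class $D+\eta A-P_m/m$ is ample. Adding to $G_m/m$ a general representative of it with small coefficients proves (2).

Finally, convexity gives $\sigma(y)\le\sigma(x)+sC$ for $y\in(1-s)x+s\Pi$. This set is a neighbourhood of $x$ in $\Pi$, so (1) yields continuity. ∎

**Lemma 3.3.** *Suppose that $t\in\Pi\setminus\Pi_Y$ and $\|u(t)\|<\epsilon$. Then there is a linear form $\ell$ on $\mathbb R^n$ such that*

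1. *$\ell(t)<0$, and $\ell\ge0$ on $\Pi_Y$,*
2. *$\ell(\mathbb Z^n)\subset\frac1c\mathbb Z$, and*
3. *$\ell(t')\ge-\frac{2d}{\epsilon}\|u(t')\|$ for all $t'\in\Pi$ with $\|u(t')\|<\epsilon$.*

*Proof.* If $\phi_*L(t)$ is nef, then $\theta_Y(L(t))$ has negative coefficient along some prime divisor of $V$. Let $\ell$ be this coefficient. It satisfies (2) because $Y$ is smooth, and (3) because $\theta\ge-u$.

Otherwise, choose an extremal ray $R$ of $\overline{NE}(Y)$ on which $\phi_*L(t)$ is negative. Let $t'\in\Pi$ and $\tau\ge1$ satisfy $\tau\|u(t')\|<\epsilon$. Apply Lemma 3.2(2) to get $G\equiv L(t')+\eta A$ and $G'\equiv M(t')+\eta A$. Put
$$\Gamma=\phi_*\big(\Delta(t')+G'+(\tau-1)G\big),\qquad\text{so that}\qquad K_Y+\Gamma\equiv\tau\phi_*(L(t')+\eta A).$$
Choose $C_Y$ with $|\operatorname{mult}_E\theta_Y(A)|\le C_Ya(E)$ for all $E$. As functions of $E$,
$$\frac{a(E,Y,\Gamma)}{a(E)}\ge\epsilon-(\tau-1)\sigma(t')+\tau\theta(t')-\tau\eta(1+C_Y)\ge\epsilon-\tau\|u(t')\|-\tau\eta(1+C_Y).$$
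So $(Y,\Gamma)$ is klt for small $\eta$.

Taking $t'=t$, the cone theorem shows that $R$ contains a curve. Let $\gamma$ be one of minimal degree, and put $\ell(t')=\phi_*L(t')\cdot\gamma$. Then (1) and (2) hold. If $\ell(t')<0$, the bound on lengths of extremal rays gives $(K_Y+\Gamma)\cdot\gamma\ge-2d$. Letting $\eta\to0$, we get $\ell(t')\ge-2d/\tau$ for every admissible $\tau$, which is (3). ∎

*Proof of Theorem 3.1.* We show that every rational polytope $Q\subset\Pi$ has a finite set $\Lambda$ of rational points with $\Pi_Y\cap Q\subset\operatorname{conv}(\Pi_Y\cap\Lambda)$ for all $Y$. We use induction on $\dim Q$, the case of a point being clear. By compactness it suffices to treat a neighbourhood of each $x\in Q$.

Put $Q_s=(1-s)x+sQ$. Below, $o(1)$ tends to zero with $s$, uniformly in $Y$.

**Step 1.** *There is a convex combination $x=\sum c_kx_k$, with $c_k>0$ and $x_k\in Q$ rational, such that for small $s$ every $\Pi_Y$ meeting $Q_s$ contains all $x_k$.*

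If $y=(1-s)x+sz\in\Pi_Y$ with $z\in Q$, then
$$(1-s)\theta(x)=\sigma(y)-s\theta(z)\ge\sigma(y)-sC .$$
By continuity of $\sigma$, this gives $\|u(x)\|=o(1)$.

In the smallest rational affine space containing $x$, a closed ball of some radius $\rho>0$ about $x$ lies in $Q$. If $x\pm w$ lie in this ball, then convexity gives $\sigma(x\pm w)\le\sigma(x)+C|w|/\rho$. Therefore
$$u(x+w)\le u(x+w)+u(x-w)\le2u(x)+2C|w|/\rho .$$

Fix $0<\eta<\rho$ with $2C\eta/\rho<\epsilon/(2dc)$. By Diophantine approximation [BCHM, Lemma 3.7.7], $x$ is a convex combination of points $x_k$ of the ball with $m_kx_k\in\mathbb Z^n$ and $|x_k-x|\le\eta/m_k$, for positive integers $m_k$. For small $s$ we get $\|u(x_k)\|<\epsilon/(2dcm_k)$. If $x_k\notin\Pi_Y$, Lemma 3.3 gives $-1/(cm_k)<\ell(x_k)<0$, which contradicts part (2) of that lemma.

**Step 2.** *Let $s$ be small, $y\in\Pi_Y$ and $1<b\le2$. If $y_1=x+b(y-x)$ lies in $Q_s$, then $y_1\in\Pi_Y$.*

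Since $y\in Q_s$, Step 1 shows that $\Pi_Y$ contains $x$ and the $x_k$. Put $y_2=2y_1-x\in Q_{2s}$. We have $\theta=\sigma$ at $x$ and at $y$. Linearity of $\theta$ and continuity of $\sigma$ then show that $\|u(y_1)\|$ and $\|u(y_2)\|$ are $o(1)$.

Suppose that $y_1\notin\Pi_Y$, and take $\ell$ from Lemma 3.3. From $\ell(y_1)<0\le\ell(y)$ we get $\ell(x)>0$. Each $\ell(x_k)$ is a non-negative multiple of $1/(cm_k)$, so $\ell(x)\ge\kappa:=\min_kc_k/(cm_k)$. Hence
$$\ell(y_2)=2\ell(y_1)-\ell(x)<-\kappa .$$
For small $s$ this contradicts Lemma 3.3(3).

**Step 3.** *Conclusion.*

Choose a rational polytope $Q'\subset Q_s$ that is a neighbourhood of $x$ in $Q$. Let $y\in\Pi_Y\cap Q'$ with $y\neq x$. The ray from $x$ through $y$ leaves $Q'$ at a point $y'$ of a proper face. Repeated use of Step 2 gives $y'\in\Pi_Y$. So we may take for $\Lambda$ the points $x_k$, together with the sets given by induction for the proper faces of $Q'$. ∎

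## 4. Big divisors on rationally connected generalised Calabi–Yau pairs

**Definition 4.1.** Let $(X,B+M)$ be Calabi–Yau of index $l$, and let $H$ be an $\mathbb R$-Cartier divisor on $X$. A *$c$-presentation* of $H$ consists of a projective log smooth couple $(V,\Sigma)$, a very ample divisor $A$, at most $c$ nef Cartier divisors $N_j$ on $V$, and a birational contraction $\phi\colon V\dashrightarrow X$, such that:

1. $\Sigma$ contains the $\phi$-exceptional divisors and the strict transform of $B$, and $M'$ descends to $V$;
2. $A$, $\Sigma$, $M_V$ and the $N_j$ have degree at most $c$;
3. on a common resolution, $q^*H\equiv G+\sum t_jp^*N_j$, where $t_j\geq0$, $G\ge0$, and $p_*G$ is supported on $\Sigma$.

No bound is imposed on the $t_j$ or on the coefficients of $G$.

**Remark 4.2.** If $H$ is nef, then $G$ is $p$-nef. So $G\le p^*p_*G$, and $G$ is supported on $p^{-1}\Sigma$. If $X$ is smooth, then by §2.1 condition (3) says that $H$ is numerically the pushforward of a non-negative combination of the $N_j$ and the components of $\Sigma$.

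**Theorem 4.3.** *Given $d$ and $l$, there is $c$ such that every big $\mathbb R$-Cartier divisor $H$ on a rationally connected Calabi–Yau generalised pair $(X,B+M)$ of dimension $d$ and index $l$ has a $c$-presentation.*

*Proof.* We use induction on $d$, the case $d=0$ being trivial. All bounds depend only on $d$ and $l$.

**Step 1.** *The class $H$ determines a Fano type fibration.*

Replace $X$ by a $\mathbb Q$-factorial crepant model extracting exactly the divisors with $a_X(E)<1$, and replace $H$ by its pullback. The extracted divisors lie in the new boundary, so a presentation on this model gives one on the original. Now $X$ is canonical and uniruled, so $K_X$ is not pseudo-effective. Let $t>0$ be maximal such that $H+tK_X$ is pseudo-effective.

Since $H$ is big, for small $\lambda>0$ there is a big klt boundary $\Theta$ with $K_X+\Theta\equiv\lambda H$. For a suitable $b\in(0,1)$, the class of $K_X+b\Theta$ is a positive multiple of $H+tK_X$. By [BCHM] it has a $\mathbb Q$-factorial good minimal model $X\dashrightarrow X_1$. Thus there are a contraction $g\colon X_1\to Z$ and an ample $\mathbb R$-divisor $H_Z$ with
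$$H_{X_1}+tK_{X_1}\equiv g^*H_Z,\qquad e:=\dim Z<d .$$

The pushforward $(X_1,B_1+M_1)$ is crepant to $(X,B+M)$, and $-K_{X_1}$ is big over $Z$. So $X_1$ is of Fano type over $Z$. By Theorem 2.3 and Lemma 2.2, $(Z,B_Z+M_Z)$ is Calabi–Yau of bounded index. By induction, $H_Z$ has a bounded presentation $(T,\Sigma_T,A_T,N_j)$.

**Step 2.** *It is enough to bound one volume.*

Take a high log resolution $X'$ with morphisms to $X$ and $X_1$, and a morphism $h\colon X'\to T$. Let $\Sigma'$ be the reduced snc divisor formed by $h^{-1}\Sigma_T$, the strict transform of $B_1$, and the divisors exceptional over $X_1$. We have $H\equiv(H+tK_X)+t(B+M)$. By Remark 4.2, the pullback $H'$ of $H$ therefore satisfies
$$H'\equiv G'+tM'+\sum t_jh^*N_j,\qquad G'\ge0,\quad\operatorname{Supp}G'\subset\Sigma'.\tag{4.1}$$

Put $N=A_T+\sum N_j$ and
$$L=K_{X'}+\Sigma'+2M'+h^*N\sim_{\mathbb Q}(\Sigma'-B')+M'+h^*N.$$
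The divisor $\Sigma'-B'$ is effective with support $\Sigma'$, so $L$ is big by (4.1).

Suppose that $\operatorname{vol}(L)$ is bounded. Then Theorem 2.1 gives a bounded couple $(V,\Sigma)$ to which $lM'$ and the $h^*N_j$ descend with bounded degree. By (4.1) this is a presentation of $H$, except that some prime divisors $E$ of $X$ may be exceptional over $V$. Such an $E$ satisfies
$$1\ge a(E,V,B_V)\ge a(E,V,\Sigma)+\tfrac1l\operatorname{mult}_E\Sigma .$$
Hence $a(E,V,\Sigma)=0$ and $\operatorname{mult}_E\Sigma\le l$. A bounded number of blow-ups of strata extracts all such divisors, and gives the required presentation.

**Step 3.** *Bounds on the general fibre.*

Let $F$ be a general fibre of $g$, and let $F'$ be the corresponding fibre of $h$. Then $F$ underlies a generalised $\frac1l$-lc Calabi–Yau pair and $-K_F$ is big. So $F$ is bounded by [Bir21].

The pushforward $L_F$ of $L|_{F'}$ is numerically $(\operatorname{Supp}B_1-B_1+M_1)|_F$. Thus $-lK_F-L_F$ is pseudo-effective, and $\operatorname{vol}(L|_{F'})$ is bounded.

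We also use the lower bound for lc thresholds on bounded $\epsilon$-lc pairs ([Bir21, Theorem 1.8], in the form [BirV, Lemma 2.10]). It gives a fixed rational $\delta\in(0,1/l)$ such that adding $\delta\Gamma_F$ to the boundary on $F$ preserves the generalised klt property, for every effective $\Gamma_F\sim_{\mathbb Q}L_F$.

**Step 4.** *The volume of $L$ is bounded.*

The argument is in the spirit of Jiang's volume bounds for Fano fibrations [Jia]. By Step 3 we may assume $e>0$. Let $F'=h^{-1}(x)$ with $x\in T$ general, and suppose that
$$\operatorname{vol}(L)>\binom de s^e\operatorname{vol}(L|_{F'}).$$
It suffices to bound $s$.

The normal bundle of $F'$ is trivial. Counting sections therefore gives an effective $\Gamma\sim_{\mathbb Q}L$ with multiplicity at least $s$ along $F'$. Put $B_\delta=B'-\delta(\Sigma'-B')+\delta\Gamma$. Then
$$K_{X'}+B_\delta+(1-\delta)M'\sim_{\mathbb Q}\delta h^*N .$$
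On the generic fibre of $g$, the pushforward of $B_\delta$ is effective because $\delta<1/l$. The resulting pair is generalised klt by Step 3. So Theorem 2.3(1) applies.

Let $\pi\colon\widetilde T\to T$ be the blow-up of $x$, and put $P_x=\pi^{-1}(x)$. Write $a_\delta(P)$ for the number (2.2) attached to the new sub-pair. There are three kinds of prime divisors $P$ on $\widetilde T$.

- If $P\subset\Sigma_T$, the minimum defining $a_Z(P)$ is attained by a component $E$ of $\Sigma'$. The new log discrepancy of $E$ is at most $(1+\delta)a_X(E)$. So $a_\delta(P)\le2a_Z(P)$.
- If $P=P_x$, blowing up $F'$ shows that $a_\delta(P)\le e-\delta s$.
- Otherwise $P$ is a divisor on $Z$ with $a_Z(P)=1$. A prime divisor of $X_1$ dominating it is not a component of $B_1$, so its strict transform is not in $\Sigma'$. Hence $a_\delta(P)\le1$.

Moreover,
$$\sum_{P\subset\Sigma_T}a_Z(P)P=\Sigma_T-B_T\equiv K_T+\Sigma_T+M_T.$$
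The new moduli part is pseudo-effective on $\widetilde T$. The canonical bundle formula and the three estimates now show that
$$\pi^*(\delta N+K_T+\Sigma_T+2M_T)-\delta sP_x$$
is pseudo-effective. Hence $\delta s\le\deg(\delta N+K_T+\Sigma_T+2M_T)$, which is bounded. ∎

## 5. Smooth models in families

**Lemma 5.1.** *Let $\mathcal Y\to S$ be a smooth projective family of $d$-folds over a smooth variety. Let $\mathcal Z\subset\mathcal Y$ be a reduced divisor with a resolution $\nu\colon\widetilde{\mathcal Z}\to\mathcal Z$ that is smooth over $S$ and birational on every fibre. Let $\mathcal H$ be a line bundle that is ample on the generic fibre and semiample on $\mathcal Y_s$. Suppose that $-K_{\mathcal Y_s}$ is nef and that every $\mathcal H$-trivial curve of $\mathcal Y_s$ lies in $\mathcal Z$. Then $\mathcal Y_s$ contains no $\mathcal H$-trivial rational curve.*

*Proof.* We may assume that $S$ is a curve and that $\mathcal H$ is ample on all other fibres. Let $\mathcal A$ be relatively ample. Suppose that there is an $\mathcal H$-trivial rational curve, and choose one, $\gamma$, of minimal $\mathcal A$-degree.

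The deformations of $\gamma$ in $\mathcal Y$ stay in $\mathcal Y_s$. By minimality they form a proper family. A component of this family has dimension at least
$$-K_{\mathcal Y}\cdot\gamma+(d+1)-3\ge d-2 .$$
Let $W\subset\mathcal Z_s$ be its locus, and let $w=\dim W$. By bend and break, the members through a general point of $W$ sweep out a set of dimension at least $d-w$; cf. [Kol, IV.2.6]. So the morphism defined by a multiple of $\mathcal H$ maps $W$ onto a variety of dimension at most $2w-d$. With $k=2w-d+1\geq 1$, the class $c_1(\mathcal H)^k$ therefore vanishes on $W$.

Let $t\ne s$. Since $\dim\mathcal Z_t=d-1$, the hard Lefschetz theorem for intersection cohomology says that
$$c_1(\mathcal H)^k\colon IH^{2w-2k}(\mathcal Z_t)\to IH^{2w}(\mathcal Z_t)$$
is bijective. By the decomposition theorem, $IH^*(\mathcal Z_t)$ is an $H^*(\mathcal Z_t)$-submodule of $H^*(\widetilde{\mathcal Z}_t,\mathbb Q)$ containing $1$; see [BBD] for both theorems. Hence
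$$\nu^*c_1(\mathcal A)^w=\nu^*c_1(\mathcal H)^k\cup\beta$$
for some $\beta\in H^*(\widetilde{\mathcal Z}_t,\mathbb Q)$.

By parallel transport, such an identity also holds on $\widetilde{\mathcal Z}_s$. Evaluate it on a $w$-dimensional subvariety mapping onto $W$. The left side is positive and the right side is zero, a contradiction. ∎

**Theorem 5.2.** *Fix $d$ and $c$. Consider the projective manifolds $Y$ of dimension $d$ with $-K_Y$ nef on which some ample $\mathbb R$-divisor has a $c$-presentation. These manifolds are bounded, and so are the maps $V\dashrightarrow Y$ of the presentations.*

*Proof.* Take a sequence $\phi_i\colon V_i\dashrightarrow Y_i$. We find a bounded subsequence.

**Step 1.** *Setting up the family.*

The divisor $R_i=K_{V_i}+M_{V_i}$ is integral, effective and of bounded degree. Its components are the $\phi_i$-exceptional divisors.

By §2.2 we may assume that the presentations are the fibres, over points $s_i$, of a log smooth family $(\mathcal V,\Sigma)\to S$ with divisors $A,N_j,R$. We may also assume that the components of $\Sigma$ have irreducible fibres. Put $M=R-K_{\mathcal V}$. Then $M$ and the $N_j$ are nef on each $V_i$, and hence on the geometric generic fibre $V_*$.

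Let $D_1,\dots,D_n$ be the list consisting of $A$, the $N_j$ and the components of $\Sigma$. Put
$$L_j=R+\tfrac12D_j=K_{\mathcal V}+M+\tfrac12D_j .$$
These divisors satisfy the assumptions of §3 on each $V_i$. They also do so on $V_*$, whose ground field is abstractly isomorphic to $\mathbb C$.

By Remark 4.2 and openness of ampleness, there is a rational vector $t^i$ with positive entries such that $\phi_{i*}L(t^i)$ is ample. After increasing the entries that correspond to exceptional divisors, $\theta_{Y_i}(L(t^i))$ has positive coefficient along each of them. Rescale so that $t^i\in\Pi$. Then $Y_i$ is the ample model of $L(t^i)$ on $V_i$.

**Step 2.** *After passing to a subsequence, all $L(t^i)$ have the same ample model on $V_*$.*

By Lemma 2.4, the ample models of $L(t^i)$ form a flat family near $s_i$. Since $Y_i$ is smooth, so is the ample model $Y_{i,*}$ on $V_*$. Also $t^i\in\Pi_{Y_{i,*}}$.

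By Theorem 3.1 we may assume that these polytopes coincide, and that all $t^i$ lie in the relative interior of one face. Let $\phi\colon\mathcal V\dashrightarrow\mathcal Y$ be the family of ample models of $L(t^1)$ near $s_1$, with geometric generic fibre $Y_*$. On $Y_*$, the divisor $\phi_*L(t)$ is nef for $t$ in that face and ample for $t=t^1$. So it is ample for every $t=t^i$. Moreover $\theta_{Y_*}(L(t^i))\ge0$.

**Step 3.** *On the geometric generic fibre, $p^*M=q^*(-K_{Y_*})$.*

For small rational $\lambda>0$, Lemma 2.4 applies at $s_1$ to both $L(t^1)$ and $L(t^1)-\lambda R$. Their divisible multiples have the same number of sections on $V_1$, hence also on $V_*$. So $R$ lies in the stable base locus of $L(t^1)$ on $V_*$, and is contracted by $\phi$. Thus $\phi_*M=-K_{Y_*}$.

Fix an integer $k\ge0$, and put $D=L(t^1)+kM$. Its ample model on $V_1$ is $Y_1$, because $\theta_{Y_1}(M)=0$ and $-K_{Y_1}$ is nef. The divisor $\phi_*L(t^1)-kK_{\mathcal Y}$ is ample on $Y_1$, hence on $Y_*$, with the same Hilbert polynomial. By Lemma 2.4,
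$$h^0(V_*,mD)=h^0(Y_*,m\phi_*D)$$
for large divisible $m$.

So every member of the free system $|m\phi_*D|$ comes from $V_*$, which means that $\theta_{Y_*}(D)\ge0$. Letting $k\to\infty$ gives $\theta_{Y_*}(M)\ge0$. The opposite inequality holds because $M$ is nef. This proves the claim.

**Step 4.** *For large $i$, the map $\phi_i$ is the fibre of $\phi$ over $s_i$.*

Choose a reduced divisor $\mathcal Z\subset\mathcal Y$ outside which $\phi^{-1}$ is an open immersion into $\mathcal V\setminus\Sigma$. Shrink $S$ so that:

- $(\mathcal Y,\mathcal Z)$ is as in Lemma 5.1;
- $\phi$ is a birational contraction on every fibre;
- a common resolution and the divisors $\theta(L_j)$, $\theta(M)$ restrict to their fibrewise counterparts.

Take $i$ large and put $Y'=\mathcal Y_{s_i}$. By Step 3, $-K_{Y'}$ is nef.

Let $H$ and $H_1$ be the restrictions to $Y'$ of $\phi_*L(t^i)$ and $\phi_*L(t^1)$. The divisor $H_1$ is ample. Since $\theta_{Y'}(L(t^i))\ge0$, we can write $H\sim_{\mathbb Q}K_{Y'}+\Gamma$ with $(Y',\Gamma)$ klt and $\Gamma$ big.

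Suppose that $H$ is not ample. Let $b\ge0$ be minimal such that $H_0=H+bH_1$ is nef. By the rationality and base point free theorems, $b$ is rational and $H_0$ is semiample. Since $H_0$ is not ample and $\Gamma$ is big, the cone theorem gives an $H_0$-trivial rational curve.

On the other hand, $H_0$ is the pushforward of a sum of three terms: a positive multiple of $A$, a nef divisor, and an effective divisor supported on $\Sigma$. For a nef divisor $N$, the divisor $q^*\phi_*N-p^*N$ is effective and lies over $\mathcal Z$. So $H_0$ is positive on every curve not contained in $\mathcal Z$. By Step 2, $H_0$ extends to a $\mathbb Q$-divisor that is ample on the generic fibre. This contradicts Lemma 5.1.

Hence $H$ is ample, and $Y'$ is the ample model of $L(t^i)$ on $V_i$. That is, $Y'=Y_i$. ∎

## 6. Elliptic fibrations of K-trivial manifolds

Throughout this section, $f\colon Y\to X$ is as in Theorem 1.2, and all bounds depend only on $d$ and $n$. Let $\Bbbk=\mathbb C(X)$. Let $Y_\Bbbk$ be the generic fibre, $J$ its Jacobian, and $\alpha\in H^1(\Bbbk,J)$ its class as a torsor.

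### 6.1. The base

Kodaira's formula gives a generalised klt pair $(X,B+M)$ with $K_X+B+M\sim_{\mathbb Q}0$. The coefficients of $B$ lie in a fixed DCC set, and $12M'\sim j^*\mathcal O(1)$ for the $j$-invariant; see [BDS, Remark 5.3]. By Lemma 2.2, the pair has bounded index $l$.

Fix an ample divisor $H_X$ on $X$. By Theorem 4.3 it has a bounded presentation $(V,\Sigma,A,N_i)$. Since $M'$ descends to $V$, the map $j\colon V\to\mathbb P^1$ is a bounded morphism.

**Lemma 6.1.** *There is a bounded reduced divisor $\Sigma^+$ on $V$ such that*
$$q^*H_X\equiv t_0p^*A+\sum t_ip^*N_i+G,$$
*where $t_0>0$, $t_i\ge0$, and $G\ge0$ is supported on $p^{-1}\Sigma^+$.*

*Proof.* Start from $q^*H_X\equiv G_1+\sum t'_ip^*N_i$, and discard the $N_i$ with $t_i'=0$. Let $\Sigma_0$ be the union of $\operatorname{Supp}p_*G_1$ and the exceptional divisors of $V\dashrightarrow X$. Write $B_V=B_V^+-B_V^-$ for the positive and negative parts. The divisor
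$$L=K_V+B_V^++M_V+\tfrac1l\Big(\Sigma_0+\sum N_i\Big)\sim_{\mathbb Q}B_V^-+\tfrac1l\Big(\Sigma_0+\sum N_i\Big)$$
is big and of bounded degree.

By effective birationality [BZ, Theorem 1.3], $|mL|$ is birational for a bounded $m$ divisible by $l$. With $e=\dim V$, this gives $h^0(kmL)\ge\binom{k+e}{e}$. The restriction of $kmL$ to a general member of $|A|$ has at most $Ck^{e-1}$ independent sections, with $C$ bounded. So $rL\sim A+G_0$ for a bounded $r$ and a bounded effective divisor $G_0$.

For small $t_0>0$, put
$$t_i=t_i'-\tfrac{t_0r}{l},\qquad G=G_1+t_0\,p^*\big(G_0-rB_V^--\tfrac rl\Sigma_0\big).$$
The required numerical equivalence holds, and $q_*G\ge0$. Since $-G$ is $q$-nef, $G\ge0$. As in Remark 4.2, $G$ is supported on the preimage of $\Sigma^+=\Sigma\cup\operatorname{Supp}G_0$. ∎

### 6.2. The torsor

Let $U\subset V$ be the complement of $\Sigma$ and, if $j$ is non-constant, of $j^{-1}\{0,1728,\infty\}$. Every prime divisor of $U$ is a divisor of $X$ outside $B$ along which $j$ is finite. By Kodaira's classification, $f$ is smooth over its generic point.

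Define an elliptic scheme $J_0\to U$ with invariant $j$ as follows. If $j$ is constant, take the constant family. Otherwise take
$$y^2=x^3-3\kappa x+2\kappa,\qquad\kappa=j/(j-1728).$$
Then $J$ is the twist of $J_0$ by a character with values in $\operatorname{Aut}J_0\subset\mu_{12}$. This character is unramified in codimension one on $U$, so it is a character of $\pi_1(U)$. Thus $J$ extends over $U$. Let $\mathbb L$ be the local system of first integral homology groups of its fibres.

The next result is a topological form of the Tate–Shafarevich finiteness in [Gro] and [EFGMS]. The use of intersection cohomology in Step 3 follows [EFGMS].

**Proposition 6.2.** *The order of $\alpha$ is bounded.*

*Proof.* The degree of a multisection kills $\alpha$, so we may assume that $H^2(Y,\mathcal O_Y)=0$. Let $P_i$ be the components of $V\setminus U$ that are divisors on $X$, and let $\gamma_i$ be small loops around them. For $R=\mathbb Q$ or $\mathbb Q/\mathbb Z$, put
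$$\mathcal K(R)=\ker\Big(H^1(\pi_1(U),\mathbb L\otimes R)\to\bigoplus_iH^1(\langle\gamma_i\rangle,\mathbb L\otimes R)\Big),$$
where $\langle\gamma_i\rangle$ is the infinite cyclic local fundamental group.

**Step 1.** *The class $l!\,\alpha$ comes from $\mathcal K(\mathbb Q/\mathbb Z)$.*

Lift $\alpha$ to $\beta\in H^1(\Bbbk,J_{\rm tors})$. For a prime divisor $P$ of $X$, let $\Bbbk_P$ be the fraction field of the strict henselisation at $P$. The Néron model shows that $J(\Bbbk_P)$ has a divisible subgroup of finite index. Hence $H^1(\Bbbk_P,J_{\rm tors})\to H^1(\Bbbk_P,J)$ is injective.

If $P$ is a divisor of $U$, then $Y_\Bbbk$ has a $\Bbbk_P$-point, so $\beta$ is unramified at $P$. By purity, $\beta$ comes from $H^1(\pi_1(U),\mathbb L\otimes\mathbb Q/\mathbb Z)$.

By (2.2), the components of the fibre over $P_i$ have multiplicity at most $l$. So $Y_\Bbbk$ has a point of degree at most $l$ over $\Bbbk_{P_i}$. Therefore $l!\,\beta\in\mathcal K(\mathbb Q/\mathbb Z)$.

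**Step 2.** *A bounded integer kills the cokernel of $\mathcal K(\mathbb Q)\to\mathcal K(\mathbb Q/\mathbb Z)$.*

Since $(V,\Sigma,j)$ is bounded and there are finitely many twists, the data $(\pi_1(U),\gamma_i,\mathbb L)$ have finitely many isomorphism types, with the loops taken up to conjugacy. Fix one type and a finite presentation of the group. Cocycles, together with trivialisations along the $\gamma_i$, are the $R$-valued solutions of a finite system of linear equations over $\mathbb Z$. The Smith normal form of this system gives the claim.

**Step 3.** *The image of $\mathcal K(\mathbb Q)$ in $H^1(\Bbbk,J)$ is zero.*

Choose an open subset $X^\circ\subset X$, with complement of codimension at least two, such that:

- $X^\circ$ is also an open subset of $V$, and $X^\circ\setminus U$ is a smooth divisor;
- $f$ is equidimensional over $X^\circ$ and smooth over $U^\circ=X^\circ\cap U$.

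Put $Y^\circ=f^{-1}X^\circ$, and let $\iota\colon U^\circ\to X^\circ$ be the inclusion. Note that $\pi_1(U^\circ)=\pi_1(U)$.

The Leray sequence of $\iota$ identifies $\mathcal K(\mathbb Q)$ with $H^1(X^\circ,\iota_*\mathbb L_{\mathbb Q})$. By the decomposition theorem, $\iota_*\mathbb L_{\mathbb Q}[-1]$ is a direct summand of $Rf_*\mathbb Q$ over $X^\circ$. So each $\xi\in\mathcal K(\mathbb Q)$ is the Leray component of a class in $H^2(Y^\circ,\mathbb Q)$ of degree zero on the general fibre.

We claim that $H^2(Y^\circ,\mathbb Q)$ is spanned by divisors. By [Bir12, Theorem 1.8], an MMP over $X$ contracts the divisors whose image has codimension at least two. It realises $Y^\circ$ as an open subset of a projective klt variety $\widehat Y$, with complement of codimension at least two.

Outside a subset of codimension three, $\widehat Y$ has quotient singularities [GKKP, Proposition 9.3]. Removing that subset does not change $IH^2$. Removing a further subset of codimension two from the resulting rational homology manifold does not change $H^2$. Thus $IH^2(\widehat Y)=H^2(Y^\circ,\mathbb Q)$, and so $H^2$ of a resolution of $\widehat Y$ surjects onto $H^2(Y^\circ,\mathbb Q)$. This resolution has $h^{2,0}=0$, which proves the claim.

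It follows that $\xi$ is a rational multiple of the Leray class of a divisor of degree zero on $Y_\Bbbk$. Such a divisor defines a point $z\in J(\Bbbk)$. Up to sign, its Leray class is the class $c(z)\in H^1(U,\mathbb L)$ given by the exponential sequence. The image of $c(z)/m$ in $H^1(\Bbbk,J_{\rm tors})$ is, again up to sign, a Kummer class of $z$. So it vanishes in $H^1(\Bbbk,J)$.

The three steps together prove the proposition. ∎

**Lemma 6.3.** *There are a bounded manifold $W$ and a bounded morphism $h\colon W\to V$ with generic fibre $Y_\Bbbk$.*

*Proof.* Let $m$ be the order of $\alpha$. The composite
$$Y_\Bbbk\to Y_\Bbbk/J[m]\simeq J\to J/\operatorname{Aut}J=J_0/\operatorname{Aut}J_0=\mathbb P^1_\Bbbk$$
has degree at most $6m^2$. Since $Y_\Bbbk$ has good reduction at all divisors of $U$, the extension $\mathbb C(Y)/\mathbb C(V\times\mathbb P^1)$ can ramify only along $(V\setminus U)\times\mathbb P^1$ and the branch divisor of $J_0\to U\times\mathbb P^1$. These divisors are bounded.

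Take a bounded log resolution $(T,D)$ of them, with $D$ containing the exceptional divisors, and a bounded very ample $A_T$. Let $\nu\colon W_0\to T$ be the normalisation in $\mathbb C(Y)$. The pair $(W_0,\nu^{-1}D)$ is lc, and
$$K_{W_0}+\nu^{-1}D+\nu^*\big((d+2)A_T+A\big)=\nu^*\big(K_T+D+(d+2)A_T+A\big)$$
is big of bounded volume. Theorem 2.1 gives a bounded birational model $W$ to which the pullback of $A$ descends with bounded degree. Since $A$ is ample on $V$, the map $W\dashrightarrow V$ is a bounded morphism. ∎

### 6.3. Choosing an ample divisor

Since $Y$ is smooth and $K_Y\equiv0$, every birational map $\chi\colon W\dashrightarrow Y$ is a birational contraction. Its exceptional divisors form the support of an effective integral divisor numerically equivalent to $K_W$, so they are bounded.

We are free to compose $\chi$ with translations by $J(\Bbbk)$. This freedom is used as in [Kaw] and [FHS].

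**Lemma 6.4.** *There are a birational map $\chi\colon W\dashrightarrow Y$ compatible with the fibrations, an ample $\mathbb Q$-divisor $H$ on $Y$, and a bounded reduced divisor $D$ on $W$, such that*
$$H\equiv\chi_*(G+G^{\rm v}),$$
*where $G\ge0$ is supported on $D$ and $G^{\rm v}$ is a vertical $\mathbb R$-divisor.*

*Proof.* Let $A_W$ be a bounded very ample effective divisor on $W$. Write $\deg_\Bbbk$ for the degree on $Y_\Bbbk$, and put $m=\deg_\Bbbk A_W$.

**Case 1:** $H^2(Y,\mathcal O_Y)=0$.

By §2.2, bounded divisors $P_i$ span $N^1(W)_{\mathbb R}$. The divisors $z_i=mP_i-(\deg_\Bbbk P_i)A_W$ span the kernel of $\deg_\Bbbk$, and they define points of $J(\Bbbk)$.

Take any $\chi$ and any ample $H$, with strict transform $H_W$. Write
$$H_W/\deg_\Bbbk H\equiv A_W/m+\sum c_iz_i .$$
Modulo vertical divisors, composing $\chi$ with translation by $z_i$ changes $c_i$ by $\pm1$. So we may assume that all $c_i\in[0,1]$.

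Then, modulo vertical divisors, $H_W$ is a non-negative combination of the bounded divisors $A_W+m\sum_{i\in I}z_i$, where $I$ runs over all sets of indices. Each of these has positive degree on $Y_\Bbbk$, so it becomes linearly equivalent to an effective divisor after adding a multiple of $h^*A$. By §2.2 these effective divisors can be chosen bounded. Let $D$ be the union of their supports.

**Case 2:** $H^2(Y,\mathcal O_Y)\ne0$.

Take a Beauville–Bogomolov cover $\widetilde Y=\prod Y_i$ [Bea], whose factors are simply connected except for at most one abelian variety. The pullback of $H_X$ is a sum of semiample classes from the factors. So the Stein factorisation of $\widetilde Y\to X$ is a product of contractions. One of them, say that of $Y_0$, is elliptic, and the others are birational.

By [Mat], $Y_0$ is not hyperkähler of dimension greater than two. Suppose that it is Calabi–Yau of dimension at least three. Then every holomorphic $2$-form on $Y$ is annihilated by the vectors tangent to a general fibre of $f$. Such a form descends to a holomorphic form on $V$, and so vanishes. This contradicts the assumption of this case. Hence $Y_0$ is a K3 surface or an abelian variety.

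In both cases, a divisor on $Y_0$ with positive degree on the fibres becomes ample after adding a vertical $\mathbb Q$-divisor. For a K3 surface this follows from Zariski's lemma. For an abelian variety it holds because all fibres are smooth.

Divisors from the other factors are vertical, so $\widetilde Y$ has the same property. Pushing forward, so does $Y$. We apply this to $\chi_*A_W$ for any $\chi$, and take $D=\operatorname{Supp}A_W$. ∎

**Theorem 6.5.** *Some ample $\mathbb R$-divisor on $Y$ has a bounded presentation, on a bounded birational modification of $W$.*

*Proof.* Choose a bounded $k$ and a divisor $\Delta\in|kA|$ such that:

- $\operatorname{Supp}\Delta$ contains $\Sigma^+$;
- the components of $\Delta$ span $N^1(V)_{\mathbb R}$;
- $h$ is smooth over $V\setminus\Delta$.

Modulo components of $h^{-1}\Delta$, every vertical divisor is a pullback from $V$. So, up to numerical equivalence, the divisor $G^{\rm v}$ of Lemma 6.4 is supported on $h^{-1}\Delta$. Choose $b>0$ with $G^{\rm v}+bh^*\Delta\ge0$.

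By Lemma 6.1, the ample divisor
$$H+\frac{bk}{t_0}f^*H_X$$
is numerically the pushforward of a non-negative combination of the $h^*N_i$ and the components of $D+h^{-1}\Delta$. Take a bounded log resolution of this last divisor together with the $\chi$-exceptional divisors. By Remark 4.2 it carries the required presentation. ∎

## 7. Proofs of the theorems and the corollary

*Proof of Theorem 1.3.* The manifold $Y$ is Calabi–Yau of index $1$, with $M=-K_Y$. By Theorem 4.3, an ample divisor on $Y$ has a $c$-presentation with $c=c(d)$. Theorem 5.2 now applies. ∎

*Proof of Theorem 1.2.* By Theorems 6.5 and 5.2, both $Y$ and the map $\chi\colon W\dashrightarrow Y$ are bounded. The general fibre of the bounded morphism $h$ has bounded degree. Hence so does its image $F$ in $Y$. ∎

*Proof of Theorem 1.1.* Since $d\ge3$, we have $H^2(Y,\mathcal O_Y)=0$. The base of a fibration of a Calabi–Yau manifold is rationally connected [BDS, Corollary 5.1]. So Theorem 1.2 applies. ∎

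*Proof of Corollary 1.4.* A bounded set of manifolds is contained in finitely many smooth projective families with connected bases. Ehresmann's theorem gives the statement about diffeomorphism types. ∎
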